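\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=3cm]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\e}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\NA}{\mathrm{NA}}
\newcommand{\norm}[1]{\left\|#1\right\|}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\supp}{supp}
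\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{remark}
\newtheorem{exa}[prop]{Example}

\title[The image of the Ricci potential moment map]{The image of the Ricci potential moment map for a Fano manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Hisamoto's moment-weight equality computes the $L^2$-distance from the origin to the image of the moment map $e^\rho-1$ of a Fano manifold. We determine the image itself. To each normalized positive smooth function $f$ we attach a valuative threshold $\delta_f$, which depends only on the distribution of $f$. The equation $e^\rho=f$, posed for a fixed symplectic form, has a smooth solution if $\delta_f>1$ and none if $\delta_f<1$. For $\delta_f=1$ its only solutions are weighted solitons. The moment-weight equalities for all $L^p$-norms and for the H-functional follow. We also show that only finitely many moment bodies occur in each dimension.
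\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Throughout, $X$ is an $n$-dimensional Fano manifold with complex structure $J_0$, and $V=(-K_X)^n$. The Ricci potential $\rho=\rho_\omega$ of a K\"ahler form $\omega\in c_1(X)$ is defined by
\[
\Ric\omega-\omega=dd^c\rho,\qquad \int_Xe^\rho\omega^n=V .
\]
Hisamoto \cite[Theorem A]{His19} found how close to $1$ the function $e^\rho$ can be in $L^2$:
\begin{equation}\label{MW}
\inf_\omega\Big[\frac1V\int_X(e^\rho-1)^2\omega^n\Big]^{1/2}
=\sup_{(\cX,\cL)}\frac{-D^\NA(\cX,\cL)}{\norm{(\cX,\cL)}_2}.
\end{equation}
The supremum is over test configurations, and it is read as zero when none of them destabilizes $X$. The same paper reproves the analogous formula of Dervan--Sz\'ekelyhidi \cite{DS20} for $H(\omega)=V^{-1}\int_X\rho e^\rho\omega^n$.

Each of these formulas gives the infimum of one functional on the set of all possible Ricci potentials. Our aim is to describe this set. Fix a K\"ahler form $\omega_0\in c_1(X)$ and put
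\[
\nu=V^{-1}\omega_0^n,\qquad \cP=\Big\{f\in C^\infty(X): f>0,\ \int_Xf\,d\nu=1\Big\}.
\]
Let $\cO$ be the set of $\omega_0$-compatible complex structures $J=\Psi^*J_0$, where $\Psi$ is a diffeomorphism isotopic to the identity. By Moser's theorem, the pairs $(\omega_0,J)$ represent exactly the K\"ahler metrics in $c_1(X)$. Define
\[
\fm\colon\cO\to\cP,\qquad \fm(J)=e^{\rho_J},
\]
where $\rho_J$ is the Ricci potential of $(\omega_0,J)$. In Donaldson's picture \cite{Don15}, $\fm-1$ is a moment map for the group $\Ham$ of Hamiltonian diffeomorphisms, and $\cO$ plays the role of a complexified orbit. We call $J$ \emph{regular} if $(\omega_0,J)$ has no non-zero Killing field.

Let $f_*$ be the non-decreasing function on $(0,1)$ with the same distribution as $f$, and let $G_f(s)=\int_0^sf_*$. For prime divisors $F$ over $X$, with log discrepancy $A(F)$, we set
\begin{equation}\label{delta}
S_f(F)=\int_0^\infty G_f\Big(\frac{\vol(-K_X-tF)}{V}\Big)dt,\qquad
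\delta_f=\inf_F\frac{A(F)}{S_f(F)}.
\end{equation}
For $f=1$ this is the usual stability threshold $\delta(X)$, see \cite{BlJ20}.

\begin{thmA}
Let $f\in\cP$.
\begin{enumerate}
\item There is a regular $J\in\cO$ with $\fm(J)=f$ if and only if $\delta_f>1$.
\item The function $f$ lies in the closure of $\fm(\cO)$ if and only if $\delta_f\ge1$. The closure may be taken in $C^\infty$ or in $L^1$.
\item Suppose $f=\fm(J)$. Then $\delta_f=1$ if and only if $f$ is a non-decreasing function of a non-constant Killing potential of $(\omega_0,J)$.
\end{enumerate}
\end{thmA}

The metrics in (3) are weighted solitons with a monotone weight, whose existence theory is developed in \cite{HL23}. For $f=1$, statement (1) is the uniform Yau--Tian--Donaldson theorem \cite{BBJ21}, which we quote. Theorem A extends it from the zero of the moment map to every value. Note that the solution in (1) is exact and smooth, although the criterion sees only the distribution of $f$ and none of its other symplectic invariants.

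The equality \eqref{MW} becomes a consequence of convex duality. Let $\lambda_\cX$ be the non-increasing function on $(0,1)$ whose distribution is the Duistermaat--Heckman measure of $(\cX,\cL)$, and write $D^\NA=L^\NA-\int_0^1\lambda_\cX$.

\begin{cor}\label{cor:MW}
For $1\le p\le\infty$ and $1/p+1/q=1$, with the convention of \eqref{MW},
\[
\inf_\omega\norm{e^\rho-1}_{L^p(\omega^n/V)}=\sup_{(\cX,\cL)}\frac{-D^\NA(\cX,\cL)}{\min_{b\in\R}\norm{\lambda_\cX-b}_{L^q}}.
\]
Moreover $\inf_\omega H(\omega)=\sup_{(\cX,\cL)}\big[-L^\NA(\cX,\cL)-\log\int_0^1e^{-\lambda_\cX}\big]$.
\end{cor}

The case $p=2$ and the last formula are the equalities in Theorems A and B of \cite{His19}.

By a \emph{density} we mean a bounded non-negative function of mean $1$ on a probability space. The definition \eqref{delta} applies to any density. By Theorem A, the counterpart of the moment polytope of an orbit closure \cite{Bri87} is the \emph{moment body}
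\[
\Pi(X)=\{g\text{ a non-decreasing density on }(0,1):\delta_g\ge1\}.
\]
It is convex, because $S_g(F)$ is linear in $g$. It also has a finiteness property. Recall that an $N$-complement is a divisor $\Gamma\in\frac1N|-NK_X|$ with $(X,\Gamma)$ log canonical, and that $F$ is an lc place of $\Gamma$ if $A(F)=\ord_F\Gamma$.

\begin{thmB}
There is $N=N(n)$ such that $\Pi(X)$ is cut out by the inequalities $S_g(F)\le A(F)$ for lc places $F$ of $N$-complements. Only finitely many sets $\Pi(X)$ occur among the Fano manifolds of dimension $n$.
\end{thmB}

Earlier work around \eqref{MW} studies extrema of individual functionals. Xia \cite{Xia21} proved versions for geodesic rays. The optimal degeneration for the H-functional was studied algebraically in \cite{HL20,BLXZ23}, and L.~Wang \cite{Wan24} extended this theory to a class of weight functions. For recent work on the Calabi functional itself, see \cite{His26,LW26}. Invariant convex functions of moment maps are considered by Lee--Sturm--Wang \cite{LSW22}. In finite dimensions Hirai \cite{Hir25} proved a duality theorem for such functions.

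The proof of Theorem A has two parts. In Section 3 we find a metric for which $e^\rho$ is majorized by $f$. For this we modify the Monge--Amp\`ere energy, and adapt K.~Zhang's quantization argument \cite{Zha21} and the variational method of \cite{BBGZ13}. In Section 4 we pass from majorization to equality. The idea of moving $f$ by diffeomorphisms and then applying an implicit function theorem is due to Kazdan--Warner \cite{KW75}. Here only weak approximation is available, and the metrics must oscillate with amplitude of order one. We build them by corrugations in the spirit of Nash \cite{Nas54}. Theorem B uses the method of Blum--Liu--Xu \cite{BLX22}.

\section{Preliminary}

\subsection{Variation of the Ricci potential}

We normalize $dd^c=\frac{\sqrt{-1}}{2\pi}\partial\bar\partial$. For $J\in\cO$ and real functions $u,v$, with $d^c=d^c_J$, put
\[
\Delta u=\frac{n\,dd^cu\wedge\omega_0^{n-1}}{\omega_0^n},\quad
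\langle du,dv\rangle=\frac{n\,du\wedge d^cv\wedge\omega_0^{n-1}}{\omega_0^n},\quad
\Box_Ju=\Delta u+\langle d\rho_J,du\rangle+u .
\]
The operator $\Box_J$ is self-adjoint on $L^2(\fm(J)\nu)$. Let $\sigma(J)$ be the first positive eigenvalue of $1-\Box_J$. By \cite[\S2.4]{Fut88}, $\sigma(J)\ge1$, and $\ker\Box_J$ consists of the Killing potentials with mean zero for $\fm(J)\nu$. Every Killing field is holomorphic, and it is Hamiltonian since $b_1(X)=0$. So $J$ is regular iff $\sigma(J)>1$, iff $\Box_J$ is invertible.

Suppose $\omega_0+dd^cv>0$. Let $\Psi_v$ be the time-one map of Moser's vector field $Y_t$, defined by $i_{Y_t}(\omega_0+t\,dd^cv)=-d^cv$. Then $\Psi_v^*(\omega_0+dd^cv)=\omega_0$ and $J_v:=\Psi_v^*J\in\cO$. The function $\fm(J_v)$ is a constant multiple of
\begin{equation}\label{n}
\fn(J,v):=\Big(\fm(J)\,e^{-v}\frac{\omega_0^n}{(\omega_0+dd^cv)^n}\Big)\circ\Psi_v .
\end{equation}
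Since $Y_0u=-\langle du,dv\rangle$, we have
\begin{equation}\label{lin}
\frac{d}{dt}\Big|_{t=0}\fn(J,tv)=-\fm(J)\,\Box_Jv .
\end{equation}

\subsection{Rearrangements}

For a bounded function $u$ on a probability space, $u_*$ and $u^*$ denote its non-decreasing and non-increasing rearrangements, and $G_u(s)=\int_0^su_*$. For functions with the same mean, $h\prec f$ means $G_h\ge G_f$. It implies $\int\chi(h)\le\int\chi(f)$ for convex $\chi$. The function $e^{\rho_\omega}$ is always considered on $(X,\omega^n/V)$.

One has $G_f(s)=\min\{\int f\chi:0\le\chi\le1,\ \int\chi=s\}$. Hence $G_f$ is concave in $f$, and $\norm{G_f-G_h}_\infty\le\norm{f-h}_{L^1}$. We also use the Hardy--Littlewood inequality $\int uf\ge\int_0^1u^*f_*$. For a density $f$ we write
\[
f_\e=(1-\e)f+\e .
\]
If $f$ is non-constant and $\e>0$, then $G_{f_\e}(s)-G_f(s)=\e(s-G_f(s))>0$ on $(0,1)$.

\begin{lem}\label{robust}
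Let $f$ be a non-constant density and let $h\prec f_\e$ with $0<\e\le1$. Let $h_j$ be densities whose distributions, essential infima and essential suprema converge to those of $h$. Then $h_j\prec f$ for large $j$.
\end{lem}

\begin{proof}
We have $\inf h\ge\inf f_\e>\inf f$, and likewise $\sup h<\sup f$. So there is $\eta>0$ such that, for large $j$, $f_*\le\inf h_j$ on $(0,\eta)$ and $f_*\ge\sup h_j$ on $(1-\eta,1)$. This gives $G_{h_j}\ge G_f$ on both intervals. On $[\eta,1-\eta]$ the functions $G_{h_j}$ converge uniformly to $G_h>G_f$.
\end{proof}

\begin{thm}[Katok, Ryff, Brown]\label{Katok}
Let $f,h\in L^\infty(X,\nu)$. If they have the same distribution, then $h$ is an $L^1$-limit of functions $f\circ\Theta_j$ with $\Theta_j\in\Ham$. If $h\prec f$, then $h$ is a weak $L^2$-limit of such functions.
\end{thm}

The first statement is Katok's Basic Lemma \cite{Kat73}, in the form of \cite[Lemma 3.2]{Lem20}. The second follows from it. Indeed, $h$ is the image of $f$ under a doubly stochastic operator \cite{Ryf65}, and such operators are weak limits of measure-preserving bijections \cite{Bro66}.

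\subsection{Finite energy metrics}

On $(X,J_0)$, let $\cH$ be the space of K\"ahler potentials for $\omega_0$, and let $\cE^1$ be the space of $\omega_0$-psh functions with finite Monge--Amp\`ere energy $E$. With $\rho_0=\rho_{\omega_0}$, put
\[
\MA(\phi)=V^{-1}(\omega_0+dd^c\phi)^n,\quad L(\phi)=-\log\int_Xe^{\rho_0-\phi}d\nu,\quad \mu_\phi=e^{L(\phi)+\rho_0-\phi}\nu .
\]
For $\phi\in\cH$ we have $e^\rho=\mu_\phi/\MA(\phi)$. Let $P(u)$ be the largest $\omega_0$-psh function below $u$, and $P(u,v)=P(\min(u,v))$.

We use the following facts from \cite{BBGZ13}. The energy $E$ is increasing and upper semicontinuous in $L^1$. The sets $\{\sup\phi=0,\ E\ge-C\}$ are $L^1$-compact, and $L$ is continuous on them. For $\phi\in\cE^1$ the function $e^{-\phi}$ lies in $L^p$ for all $p<\infty$, and for continuous $u$,
\begin{equation}\label{proj}
\frac{d}{dt}\Big|_{t=0}E(P(\phi+tu))=\int_Xu\MA(\phi).
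\end{equation}
By \cite{Dar15}, $d_1(\phi,\psi)=E(\phi)+E(\psi)-2E(P(\phi,\psi))$ is a distance on $\cE^1$. For $\psi\le\phi$ and $\tau\in\R$, the inequality $d_1(\psi,\tau)\le d_1(\psi,\phi)+d_1(\phi,\tau)$ reads
\begin{equation}\label{contract}
E(P(\phi,\tau))-E(P(\psi,\tau))\le E(\phi)-E(\psi).
\end{equation}

\subsection{Thresholds and non-Archimedean energies}

Write $v_F(t)=V^{-1}\vol(-K_X-tF)$, and let $T(F)$ be its first zero. Then $T(F)\le A(F)/\alpha$, where $\alpha>0$ is Tian's invariant \cite{BlJ20}. Therefore
\begin{equation}\label{Lip}
|\delta_f^{-1}-\delta_h^{-1}|\le\alpha^{-1}\norm{G_f-G_h}_\infty .
\end{equation}
Also $h\prec f$ implies $\delta_h\le\delta_f$.

On the Okounkov body of a flag starting with $F$, the first coordinate has range $[0,T(F)]$, and $v_F(t)$ is the proportion of the body where it exceeds $t$ \cite{LM09,BC11}. The slab between $t$ and $t'$ contains a homothetic copy of the body with ratio $(t'-t)/T(F)$. So
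\begin{equation}\label{slab}
v_F(t)-v_F(t')\ge\big((t'-t)/T(F)\big)^n\qquad(0\le t<t'\le T(F)).
\end{equation}
Let $\lambda_F\colon[0,1]\to[0,T(F)]$ be the inverse of $v_F$. Then $S_f(F)=\int_0^1\lambda_Ff_*$.

\begin{lem}\label{strict}
If $f$ is a non-constant density and $\delta_{f_\e}\ge1$ for some $\e\in(0,1]$, then $\delta_f>1$.
\end{lem}

\begin{proof}
By \eqref{slab}, $3^{-n}\le v_F\le1-3^{-n}$ on the middle third of $[0,T(F)]$. Hence $S_{f_\e}(F)-S_f(F)\ge cT(F)\ge cS_f(F)$, with $c>0$ independent of $F$.
\end{proof}

A test configuration defines a geodesic ray starting from any given $\omega$. Its initial velocity has the distribution of $\lambda_\cX$ \cite{His16}. Along the ray, $L$ is convex \cite{Bern15} with slope $L^\NA$ at infinity \cite{Berm16}. The initial slope is the integral of the velocity against $V^{-1}e^\rho\omega^n$. So the Hardy--Littlewood inequality gives
\begin{equation}\label{easy}
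L^\NA(\cX,\cL)\ge\int_0^1\lambda_\cX\,(e^{\rho_\omega})_* .
\end{equation}

Let $R_m=H^0(X,-mK_X)$ and $N_m=\dim R_m$, with $m$ large and divisible. A basis $(s_i)$ of $R_m$ with weights $\lambda_i\in\Q$ defines a test configuration. Its filtration on $R_{mk}$ is generated by the monomials in the $s_i$, where $s_i$ has weight $m\lambda_i$. By \cite{BHJ17},
\begin{equation}\label{LNA}
L^\NA=\min_v\Big\{A(v)+\max_i\big(\lambda_i-v(s_i)/m\big)\Big\},
\end{equation}
where $v=c\ord_F$ with $c\in\Q_{\ge0}$, and $A(v)=cA(F)$. This number is also the slope of $t\mapsto L(\frac1m\log\sum_ie^{tm\lambda_i}|s_i|^2)$. By \cite{Bern15} it is therefore convex in $(\lambda_i)$. Being homogeneous, it is subadditive.

\begin{lem}\label{approx}
Let $\kappa=\sum_jc_j\min(\lambda_{F_j},\tau_j)$ be a finite sum with $c_j,\tau_j\in\Q_{>0}$. There are test configurations $(\cX_m,\cL_m)$, defined by weighted bases, with
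\[
L^\NA(\cX_m,\cL_m)\le\sum_jc_jA(F_j),\qquad 0\le\lambda_{\cX_m}\le\max\kappa,
\]
and such that $\lambda_{\cX_m}$ converges in $L^1$ to some $\lambda\prec\kappa$. If the sum has one term, then $\lambda=\kappa$.
\end{lem}

\begin{proof}
Consider a multiplicative, linearly bounded filtration of $\bigoplus R_m$ with rational jumping numbers $m\lambda_{m,i}$. The distributions of the $\lambda_{m,i}$ converge \cite{BC11}. The Duistermaat--Heckman measures of the test configurations defined by adapted bases of $R_m$ have the same limit \cite[\S3]{BoJ21}.

For one term, give $s\in R_m$ the weight $c\min(\ord_F(s)/m,\tau)$, and take $v=c\ord_F$ in \eqref{LNA}. For several terms, combine filtrations successively as in \cite{BLXZ23}, by $\cF^aR_m=\sum_{b+b'\ge a}\cF_0^bR_m\cap\cF_1^{b'}R_m$. This filtration is multiplicative, and in a basis adapted to both $\cF_0$ and $\cF_1$ the weights add. The claims follow from the subadditivity of \eqref{LNA} and from $(u+u')^*\prec u^*+u'^*$.
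\end{proof}

Taking $\kappa=\lambda_F$ and using \eqref{easy}, we obtain
\begin{equation}\label{nec}
\delta_{\fm(J)}\ge1\qquad\text{for every }J\in\cO .
\end{equation}

\section{Construction of a metric with majorized Ricci potential}

The goal of this section is the following.

\begin{prop}\label{major}
Let $f$ be a non-constant density with $\delta_f>1$. Then $\fm(J)\prec f$ for some regular $J\in\cO$.
\end{prop}

\subsection{A modified Monge--Amp\`ere energy}

By \eqref{Lip} we can choose $\e>0$ and a convex piecewise linear function $G\ge G_{f_\e}$ with rational vertices, such that $G(0)=0$, $G(1)=1$ and $\delta_{G'}>1$. Write $G(s)=\sum_kc_k(s-r_k)_+$ with $c_k>0$ and $0\le r_k<1$. Then $\sum_kc_k(1-r_k)=1$. For a function $u$ on a probability space, put
\begin{equation}\label{IG}
I_G(u)=\int_0^1u^*G'=\sum_kc_k\sup_{\tau\in\R}\Big[\int\min(u,\tau)-r_k\tau\Big].
\end{equation}
The equality holds because the $k$-th supremum is $\int_{r_k}^1u^*$. In imitation of this we define, for $\phi\in\cE^1$,
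\[
E_r(\phi)=\sup_{\tau\in\R}\big[E(P(\phi,\tau))-r\tau\big],\qquad E_G=\sum_kc_kE_{r_k}.
\]
Both $I_G$ and $E_G$ are increasing and commute with adding constants.

Suppose $\sup\phi=0$. Then $E(P(\phi,\tau))\le\min(E(\phi),\tau)$, with equality for $\tau\ge0$. So the supremum defining $E_r$ is attained in $[E(\phi)/(1-r),0]$, and $E_r(\phi)\le(1-r)E(\phi)$. In particular $E_G(\phi)\le E(\phi)$.

The functional $E_r$ is upper semicontinuous on $\{\sup\phi=0,\ E\ge-C\}$. To see this, let $\phi_j\to\phi$ and let $\tau_j$ be optimal for $\phi_j$. Along a subsequence, $\tau_j\to\tau$ and $P(\phi_j,\tau_j)$ converges in $L^1$ to some $\psi\le P(\phi,\tau)$. The claim follows from the semicontinuity and monotonicity of $E$.

\begin{lem}\label{coercive}
There are $\eta\in(0,1)$ and $C$ such that $L(\phi)\ge(1-\eta)E_G(\phi)+\eta\sup\phi-C$ on $\cE^1$.
\end{lem}

\begin{proof}
By decreasing regularization we may assume $\phi\in\cH$, and we normalize $\sup\phi=0$. Fix $1<\gamma'<\gamma<\delta_{G'}$. We regard vectors in $\R^{N_m}$ as functions on a uniform probability space.

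\emph{Step 1.} For a basis $s=(s_i)$ of $R_m$, put
\[
U_s=-I_G\big((-\tfrac1m\log|s_i|^2)_i\big)=\max_\pi\sum_i\frac{g_{\pi(i)}}m\log|s_i|^2 .
\]
Here $g_i=G(i/N_m)-G((i-1)/N_m)\in\Q_{>0}$, and $\pi$ runs over permutations. This is an $\omega_0$-psh function with analytic singularities. Its order along $F$ is
\[
I_G\big((\tfrac1m\ord_Fs_i)_i\big)\le\int_0^{T(F)}G\Big(\frac{\dim\{s'\in R_m:\ord_Fs'\ge mt\}}{N_m}\Big)dt .
\]
Fix a flag on $X$, and let $\Sigma$ be the Okounkov body of $-K_X$. Let $\Sigma_t\subset\Sigma$ be the body of the graded linear series in the integrand. For $t<T(F)$ its volume is $v_F(t)|\Sigma|$ \cite{BC11}. The dimension in the integrand is at most $\#(m\Sigma_t\cap\Z^n)\le m^n|\Sigma_t|+Cm^{n-1}$. By convexity of $\Sigma_t$, the constant $C$ depends only on $\Sigma$. Thus the order of $U_s$ along $F$ is at most
\[
S_{G'}(F)+O(1/m)T(F)\le\big(\delta_{G'}^{-1}+O(1/m)\big)A(F),
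\]
uniformly in $F$ and $s$. For large $m$ the integrability threshold of $U_s$ therefore exceeds $\gamma$. By Demailly--Koll\'ar \cite{DK01}, $\int e^{-\gamma U_s}d\nu$ is then continuous in $s$. So it is bounded on the compact set of $L^2(\nu)$-orthonormal bases.

\emph{Step 2.} For continuous $\psi$, let $e^{-m\lambda_i(\psi)}$ be the ordered eigenvalues of $\int|s|^2e^{-m\psi}d\nu$ relative to $\int|s|^2d\nu$ on $R_m$. By \cite[\S4.3]{Zha21}, for $0<\zeta<1$ and $m\ge m_0(\zeta)$,
\[
E(\psi)\le\frac1{N_m}\sum_i\lambda_i((1-\zeta)\psi)+\zeta\sup\psi
\]
for all $\psi\in\cH$. By uniform approximation this holds for continuous $\omega_0$-psh $\psi$. Apply it to $\psi=P(\phi,\tau)$ with $\tau\le0$. Put $\lambda_i=\lambda_i((1-\zeta)\phi)$ and $\tau'=(1-\zeta)\tau$. The min-max principle gives $\lambda_i((1-\zeta)\psi)\le\min(\lambda_i,\tau')$. Hence
\[
E(P(\phi,\tau))-r\tau\le\frac1{N_m}\sum_i\min(\lambda_i,\tau')-r\tau'+\zeta(1-r)\tau .
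\]
The last term is non-positive, so $E_G(\phi)\le I_G(\lambda)$.

\emph{Step 3.} Take an orthonormal eigenbasis $(s_i)$ for $(1-\zeta)\phi$, and put $\chi=\max_i(\lambda_i+\frac1m\log|s_i|^2)$. Then $\int e^{m(\chi-(1-\zeta)\phi)}d\nu\le N_m$. Applying $I_G$ to the inequalities $\lambda_i\le\chi-\frac1m\log|s_i|^2$ gives
\[
\chi\ge I_G(\lambda)+U_s\ge E_G(\phi)+U_s .
\]
Write $1=a\gamma'+(1-a)\alpha_0$ with $0<\alpha_0<\min(\alpha,1)$ and $0<a<1$. Choose $\zeta$ so small that $p=\gamma'/(1-\zeta)$ satisfies $p<\gamma$ and $ap<1$. Then fix a large $m$ with $pm/(m-p)\le\gamma$. H\"older's inequality and Step 1 give
\[
\int e^{-\gamma'\phi}d\nu\le N_m^{p/m}\Big(\int e^{-\frac{pm}{m-p}\chi}d\nu\Big)^{1-p/m}\le Ce^{-pE_G(\phi)} .
\]
The integral $\int e^{-\alpha_0\phi}d\nu$ is uniformly bounded. A second use of H\"older's inequality yields $L(\phi)\ge apE_G(\phi)-C$.
\end{proof}

\subsection{The minimizer and its regularization}

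By Lemma \ref{coercive}, $L-E_G\ge-\eta E-C$ when $\sup\phi=0$. By semicontinuity, $L-E_G$ has a minimizer $\phi\in\cE^1$ with $\sup\phi=0$.

\begin{lem}\label{EL}
We have $\mu_\phi=h\MA(\phi)$, where $h\prec f_\e$ on $(X,\MA(\phi))$.
\end{lem}

\begin{proof}
Let $u$ be continuous, $t>0$ and $\phi_t=P(\phi+tu)$. Let $\tau$ be optimal for $E_r(\phi)$, and let $c\in\R$. The function $\psi_t=P(\phi-t(c-u)_+)$ lies below both $\phi$ and $\phi_t-tc$. By \eqref{contract} and \eqref{proj},
\begin{align*}
E_r(\phi_t)&\ge E(P(\phi_t,\tau+tc))-r(\tau+tc)\\
&\ge E(P(\psi_t,\tau))-r\tau+(1-r)tc\\
&\ge E_r(\phi)+t\Big[\int\min(u,c)\MA(\phi)-rc\Big]+o(t).
\end{align*}
On the other hand $L(\phi_t)\le L(\phi+tu)=L(\phi)+t\int u\,d\mu_\phi+o(t)$. Optimize $c$ for each $r=r_k$. By minimality and \eqref{IG}, we get $\int u\,d\mu_\phi\ge I_G(u)$, where $I_G$ is taken on $(X,\MA(\phi))$.

Approximating indicator functions, we obtain $\mu_\phi(B)\ge G(\MA(\phi)(B))$ for every Borel set $B$. Applied to $B$ and to its complement, this gives $\e\MA(\phi)\le\mu_\phi\le G'(1)\MA(\phi)$. So $h$ exists and $\MA(\phi)$ has no atoms. Taking the infimum over sets $B$ of given measure gives $G_h\ge G\ge G_{f_\e}$.
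\end{proof}

\begin{proof}[Proof of Proposition \ref{major}]
The measure $\MA(\phi)=h^{-1}\mu_\phi$ has an $L^2$ density. By Ko{\l}odziej's theorem and uniqueness in $\cE^1$, $\phi$ is continuous \cite{GZ17}. Choose smooth $\chi_j\to\phi$ uniformly, and smooth $h_j\to h$ almost everywhere with $\inf h\le h_j\le\sup h$. By Yau's theorem there are $\phi_j\in\cH$ with $\sup\phi_j=0$ and
\[
\MA(\phi_j)=b_jh_j^{-1}\mu_{\chi_j},
\]
where the constants $b_j$ tend to $1$. These measures have uniformly bounded densities and converge to $\MA(\phi)$ in $L^1$. By Ko{\l}odziej's stability theorem \cite{Kol03}, $\phi_j\to\phi$ uniformly. Hence the Ricci potential of $\phi_j$ satisfies $e^{\rho_j}/h_j\to1$ uniformly. The functions $e^{\rho_j}$ thus satisfy the hypotheses of Lemma \ref{robust}. This remains true after sufficiently $C^2$-small changes of the $\phi_j$.

It remains to remove the Killing fields by such a change. Choose finitely many points at which no non-zero holomorphic vector field vanishes simultaneously. In holomorphic coordinates $z$ centered at each point, add $\chi(z/r)(P_3+P_4)$ to the potential. Here $\chi$ is a cut-off function and $P_d$ is a real homogeneous polynomial of degree $d$. The $C^2$-norm of this change is $O(r)$.

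Let $\Delta_0$ be the Laplacian with coefficients frozen at the point. The linear Taylor term of $\rho$ changes by $-\Delta_0P_3$. The quadratic term changes by $-\Delta_0P_4$ plus a term determined by $P_3$. Since $\Delta_0$ is surjective on polynomials, we can make each chosen point a non-degenerate critical point of $\rho$. A Killing field preserves $\rho$, so it vanishes at these points and is zero.
\end{proof}

\section{Construction of oscillating metrics}

Let $\cR=\{\fm(J):J\in\cO\text{ regular}\}$. This set is invariant under $\Ham$. We shall prove:

\begin{prop}\label{flex}
If $h\in\cR$, $f\in\cP$ and $h\prec f$, then $f\in\cR$.
\end{prop}

\subsection{A quantitative implicit function theorem}

Norms are taken with respect to a fixed Riemannian metric.

\begin{lem}\label{IFT}
There is $N_0$ with the following property. Let $\Lambda\ge2$, $J\in\cO$ and $f\in\cP$. Assume that the $C^4$-norms of $J$, $f^{\pm1}$ and $\fm(J)^{\pm1}$ are at most $\Lambda$, and that
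\[
\sigma(J)\ge1+\Lambda^{-1},\qquad\norm{f-\fm(J)}_{C^3}\le\Lambda^{-N_0}.
\]
Then $f\in\cR$. In particular, $\cR$ is open in $\cP$ for the $C^\infty$ topology.
\end{lem}

\begin{proof}
We first construct a Moser map without loss of derivatives. For a $C^1$-small $1$-form $\beta$, define a diffeomorphism by $\Phi_\beta(x)=\exp_xY(x)$, where $i_Y\omega_0=\beta$. Consider
\[
\beta\mapsto(\Phi_\beta^*\omega_0-\omega_0,\ d^*\beta).
\]
This is a smooth map from $C^{2,1/2}$ to the space of pairs of an exact $2$-form and a function of mean zero, both of class $C^{1,1/2}$. Its derivative $(d,d^*)$ at $0$ is an isomorphism, since $b_1(X)=0$. We thus get a smooth map $\gamma\mapsto B(\gamma)$ near $0$ in $C^{2,1/2}$, with $B(0)=0$, $DB(0)=\mathrm{id}$, and
\[
\Phi_{B(\gamma)}^*\omega_0=\omega_0+d\gamma,\qquad d^*B(\gamma)=d^*\gamma .
\]
The form $\beta=B(\gamma)$ solves $d^*(\Phi_\beta^*\omega_0-\omega_0)+dd^*\beta=(d^*d+dd^*)\gamma$. This quasilinear system is elliptic, as its principal part is close to that of the Hodge Laplacian. So $\gamma\in C^{k,1/2}$ implies $\beta\in C^{k,1/2}$ for all $k\ge2$.

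Now let $d^c=d^c_J$. For small $u\in C^{3,1/2}$, put $\Phi=\Phi_{B(d^cu)}$ and
\[
\Xi(u)=\log\frac{(\omega_0+dd^cu)^n}{\omega_0^n}+u+(\log f)\circ\Phi-\rho_J\ \in C^{1,1/2}.
\]
Below, $C$ denotes exponents independent of $\Lambda,J,f$ and $N_0$. We have $\norm{\Xi(0)}\le\Lambda^{C-N_0}$, and $\norm{D^2\Xi}\le\Lambda^C$ on a ball of radius $\Lambda^{-C}$. Moreover
\[
D\Xi(0)u=\Box_Ju+\langle d(\log f-\rho_J),du\rangle ,
\]
and the last term has operator norm at most $\Lambda^{C-N_0}$.

The inverse of $\Box_J$ has norm at most $\Lambda$ on $L^2(\fm(J)\nu)$. The constants in the Schauder estimates for $\Box_J$ are polynomial in $\Lambda$, as one sees by freezing the coefficients and rescaling balls of radius $\Lambda^{-C}$. Hence $\Box_J^{-1}\colon C^{1,1/2}\to C^{3,1/2}$ has norm at most $\Lambda^C$. For large $N_0$, the contraction principle gives $u$ with $\Xi(u)=0$ and $\norm{u}_{C^{3,1/2}}\le\Lambda^{C-N_0}$.

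If $u\in C^{k+1,1/2}$ with $k\ge2$, then $\Phi\in C^{k,1/2}$, and the equation $\Xi(u)=0$ gives $u\in C^{k+2,1/2}$. So $u$ and $\Phi$ are smooth. Put $J'=(\Phi^{-1})^*J\in\cO$. The equation says that $\fm(J')$ is a constant multiple of $f$, so $\fm(J')=f$.

Finally, $(\omega_0,J')$ is isomorphic to $(\omega_0+dd^cu,J)$. The metric and the weighted measure of the latter agree with those of $(\omega_0,J)$ up to factors $1+O(\Lambda^{C-N_0})$. By the Rayleigh quotient the same is true of $\sigma$. So $\sigma(J')>1$.
\end{proof}

\subsection{Corrugation}

Let $\T=\R/\Z$. Fix $\psi\in C^\infty(X)$ and a compact set $K\subset\{d\psi\ne0\}$. Let $\cA$ be the space of smooth functions of $(x,\theta)\in X\times\T$ that are independent of $\theta$ for $x\notin K$. A bar denotes the mean over $\theta$. For $\hbar>0$, put $\iota_\hbar(x)=(x,\psi(x)/\hbar)$.

\begin{lem}\label{corr}
Let $\hat f_\hbar\in\cA$ be positive functions, depending smoothly on $\hbar\in[0,1]$, with $\hat f_\hbar\circ\iota_\hbar\in\cP$ for $\hbar>0$. If the $\theta$-mean of $\hat f_0$ lies in $\cR$, then $\hat f_\hbar\circ\iota_\hbar\in\cR$ for small $\hbar>0$.
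\end{lem}

\begin{proof}
Write the mean as $\fm(J)$ with $J$ regular. Put $k_0=\hat f_0/\fm(J)$.

\emph{Step 1: the ansatz.} Let $v\in C^\infty(X)$ be $C^2$-small, and let $k\in\cA$ be positive with $\bar k=1$. In this step $d^c$ and $\langle\,,\rangle$ refer to $J_v$. Put $q=\langle d\psi,d\psi\rangle$.

Let $\kappa_x\colon\R\to\R$ be the primitive of $k(x,\cdot)$ for which the periodic function $\kappa_x-\mathrm{id}$ has mean zero. By a change of variable, $\kappa_x^{-1}-\mathrm{id}$ also has mean zero. It vanishes for $x\notin K$. So there is a unique smooth $w$, supported in $K\times\T$, with $\bar w=0$ and
\[
\theta+q\,w_\theta=\kappa_x^{-1}(\theta).
\]
In particular $1+qw_{\theta\theta}>0$. Set $\phi=\hbar^2w\circ\iota_\hbar$. Then $dd^c\phi$ is the value at $\theta=\psi/\hbar$ of the $\theta$-dependent form
\[
\eta_\hbar=w_{\theta\theta}\,d\psi\wedge d^c\psi+\hbar\,(dw_\theta\wedge d^c\psi+d\psi\wedge d^cw_\theta+w_\theta\,dd^c\psi)+\hbar^2dd^cw ,
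\]
where $d$ and $d^c$ act on $x$ only. The form $\eta_0$ has complex rank at most one, and $(\omega_0+t\eta_0)^n=(1+tqw_{\theta\theta})\omega_0^n$. Hence $\omega_0+t\eta_\hbar$ is uniformly positive for $t\in[0,1]$ and small $\hbar$.

Define $Z_t$ by $i_{Z_t}(\omega_0+t\eta_\hbar)=-w_\theta d^c\psi-\hbar d^cw$. Let $\hat\Psi_\hbar$ be the time-one map of the vector field
\[
\hbar Z_t+d\psi(Z_t)\,\partial_\theta
\]
on $X\times\T$. It is smooth up to $\hbar=0$. For $\hbar>0$ the field is tangent to the image of $\iota_\hbar$, where it projects to Moser's field for $\phi$. So $\hat\Psi_\hbar\circ\iota_\hbar=\iota_\hbar\circ\Psi_\phi$. Put
\[
T_\hbar(v,k)=\Big(\fn(J,v)\,e^{-\hbar^2w}\frac{\omega_0^n}{(\omega_0+\eta_\hbar)^n}\Big)\circ\hat\Psi_\hbar\ \in\cA .
\]
By \eqref{n}, $T_\hbar(v,k)\circ\iota_\hbar$ is a constant multiple of $\fm((J_v)_\phi)$. If $(v,k)$ depends smoothly on parameters, then $T_\hbar(v,k)$ is jointly smooth in these parameters and in $\hbar\ge0$.

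At $\hbar=0$ the flow fixes $x$ and satisfies $\dot\theta=-qw_\theta/(1+tqw_{\theta\theta})$. So $\theta+tqw_\theta$ is conserved, and $\hat\Psi_0(x,\theta)=(x,\kappa_x(\theta))$. Since $1+qw_{\theta\theta}=(\kappa_x^{-1})'$, we obtain
\begin{equation}\label{T0}
T_0(v,k)=\fn(J,v)\,k .
\end{equation}

\emph{Step 2: solution to any order.} We claim that for each $j\ge1$ there is a family $(v_\hbar,k_\hbar)$, polynomial in $\hbar$ and equal to $(0,k_0)$ at $\hbar=0$, with
\[
T_\hbar(v_\hbar,k_\hbar)-\hat f_\hbar=\hbar^jH_\hbar ,
\]
where $H_\hbar\in\cA$ is smooth for small $\hbar\ge0$. For $j=1$ the constant family works.

By \eqref{lin} and \eqref{T0}, the derivative of $T_0$ at $(0,k_0)$ is $(\dot v,\dot k)\mapsto\fm(J)(\dot k-k_0\Box_J\dot v)$. It takes the value $H_0$ at
\[
\dot v=-\Box_J^{-1}\big(\bar H_0/\fm(J)\big),\qquad\dot k=(H_0-k_0\bar H_0)/\fm(J).
\]
Here $\dot k\in\cA$ has $\theta$-mean zero. By Taylor's formula, subtracting $\hbar^j(\dot v,\dot k)$ from the family improves $j$ to $j+1$. This proves the claim.

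\emph{Step 3: the spectral gap.} Fix $j>7N_0+3$. Let $\phi_\hbar$ be the potential of Step 1 for $(v_\hbar,k_\hbar)$, and let $J^\hbar=(J_{v_\hbar})_{\phi_\hbar}$. We claim that
\begin{equation}\label{gap}
\liminf_{\hbar\to0}\sigma(J^\hbar)\ge\sigma(J)>1 .
\end{equation}
We may work with the isomorphic structure $(\omega_0+dd^c\phi_\hbar,J_{v_\hbar})$. Let $g_\hbar$ be its Riemannian metric, scaled to be dual to its pairing $\langle\,,\rangle$, and let $g$ be that of $(\omega_0,J)$. The $g_\hbar$ are uniformly equivalent to $g$. They converge weakly to $g$, because $d^c\phi_\hbar=O(\hbar)$ and $J_{v_\hbar}\to J$ smoothly. The weighted measure $\mu_\hbar$ is proportional to $e^{-\phi_\hbar}\fm(J_{v_\hbar})\nu$. Its density converges uniformly to that of $\mu=\fm(J)\nu$.

Take normalized first eigenfunctions $u_\hbar$ along a sequence realizing the lower limit. A subsequence converges weakly in $W^{1,2}$, and strongly in $L^2$, to some $u$ with $\int u\,d\mu=0$ and $\int u^2d\mu=1$. For each smooth vector field $Y$,
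\[
\sigma(J^\hbar)=\int|du_\hbar|^2_{g_\hbar}d\mu_\hbar\ge\int\big(2du_\hbar(Y)-g_\hbar(Y,Y)\big)d\mu_\hbar .
\]
The right side tends to $\int(2du(Y)-g(Y,Y))d\mu$. The supremum of this over $Y$ is $\int|du|_g^2d\mu\ge\sigma(J)$, which proves \eqref{gap}.

\emph{Step 4: the exact solution.} Put $f=\hat f_\hbar\circ\iota_\hbar$. Both $f$ and $\fm(J^\hbar)$ have mean $1$, so the constant of proportionality in Step 1 is $1+O(\hbar^j)$. Each derivative of a function composed with $\iota_\hbar$ costs a factor $\hbar^{-1}$. Thus $\norm{f-\fm(J^\hbar)}_{C^3}=O(\hbar^{j-3})$, and $f^{\pm1}$ and $\fm(J^\hbar)^{\pm1}$ are $O(\hbar^{-4})$ in $C^4$. The tensor $J^\hbar$ also involves the differentials of $\Psi_{\phi_\hbar}$ and of its inverse. These maps are induced by $\hat\Psi_\hbar^{\pm1}$, so $J^\hbar$ is $O(\hbar^{-6})$ in $C^4$. By \eqref{gap}, Lemma \ref{IFT} applies with $\Lambda=\hbar^{-7}$ for small $\hbar$.
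\end{proof}

\subsection{From corrugation to majorization}

\begin{proof}[Proof of Proposition \ref{flex}]
The set $\cS=\cP\setminus\cR$ is $\Ham$-invariant and $C^\infty$-closed in $\cP$. We show that a heat semigroup preserves it.

Let $a,\psi\in C^\infty(X)$ with $d\psi\neq0$ on $K=\supp a$. Write $Y_u$ for the Hamiltonian vector field of $u$, and put $b(\theta)=\pi^{-1}\sin2\pi\theta$. Through $\iota_\hbar$, the Hamiltonian field of $\hbar\,a\,b(\psi/\hbar)$ lifts to
\[
W_\hbar=ab'\,Y_\psi+\hbar\,b\,Y_a-b\,(Y_\psi a)\,\partial_\theta .
\]
Let $\Theta_{s,\theta}(x)$ be the $X$-component of $e^{sW_0}(x,\theta)$, and define
\[
M_su=\int_\T u\circ\Theta_{s,\theta}\,d\theta .
\]
Since $W_0$ preserves $\nu\otimes d\theta$, the operator $M_s$ preserves $\cP$. Given $u\in\cP$, apply Lemma \ref{corr} to $\hat f_\hbar=u\circ\mathrm{pr}_X\circ e^{sW_\hbar}$. The function $\hat f_\hbar\circ\iota_\hbar$ lies in the $\Ham$-orbit of $u$. So $M_su\in\cR$ implies $u\in\cR$. In other words, $M_s\cS\subset\cS$.

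The $\theta$-mean of $W_0u$ is zero. That of $W_0^2u$ is $2Y_\psi(a^2Y_\psi u)$, because $\int b'^2=-\int bb''=2$. Hence, in Sobolev norms and for small $s$,
\begin{equation}\label{consist}
\norm{M_su-u-s^2Y_\psi(a^2Y_\psi u)}_{H^k}\le C_k|s|^3\norm{u}_{H^{k+3}} .
\end{equation}
We also have
\begin{equation}\label{stable}
\norm{M_su}_{H^k}\le(1+C_ks^2)\norm{u}_{H^k}.
\end{equation}
Indeed, $\Theta_{s,\theta}$ is a smooth family of diffeomorphisms with initial velocity $b'(\theta)aY_\psi$. After a change of variable, $\norm{u\circ\Theta_{s,\theta}}_{H^k}^2$ is the integral of a quadratic form $Q_0+sb'(\theta)Q_1+O(s^2)$ in the $k$-jet of $u$. The linear term has $\theta$-mean zero, and Jensen's inequality gives \eqref{stable}.

Choose finitely many pairs $(a_i,\psi_i)$ such that the fields $a_iY_{\psi_i}$ span $TX$ everywhere. Then $\cD u=\sum_iY_{\psi_i}(a_i^2Y_{\psi_i}u)$ is elliptic and symmetric on $L^2(\nu)$, and $e^{t\cD}$ preserves $\cP$. Let $M$ be the product of the corresponding operators $M_s$, with $s^2=t/j$. By \eqref{consist} and \eqref{stable}, $M-e^{s^2\cD}$ is $O(s^3)$ from $H^{k+4}$ to $H^k$, and the powers $M^i$ with $i\le j$ are uniformly bounded on $H^k$. Therefore
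\[
M^ju-e^{t\cD}u=\sum_{i=0}^{j-1}M^{j-1-i}(M-e^{s^2\cD})e^{is^2\cD}u=O(j^{-1/2})
\]
in every $H^k$. Since $\cS$ is closed, $e^{t\cD}\cS\subset\cS$.

Now suppose $f\in\cS$. By Theorem \ref{Katok}, $f\circ\Theta_j\to h$ weakly for some $\Theta_j\in\Ham$. For $t>0$ we then have $e^{t\cD}(f\circ\Theta_j)\to e^{t\cD}h$ in $C^\infty$. So $e^{t\cD}h\in\cS$. Letting $t\to0$ gives $h\in\cS$, a contradiction.
\end{proof}

\section{Proof of the image theorem}

\subsection{Regular values and boundary values}

\begin{lem}\label{inward}
Let $f=\fm(J)$ be non-constant. Then $\delta_f>1$, or $f$ is a non-decreasing function of a non-constant Killing potential.
\end{lem}

\begin{proof}
Let $\mathfrak k$ be the finite-dimensional space of Killing potentials with $\nu$-mean zero. Consider the convex cone generated by the functions $f\circ\Theta-f$, $\Theta\in\Ham$, and its $L^2(\nu)$-projection to $\mathfrak k$.

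Suppose first that the projection is all of $\mathfrak k$. Then there are $c_i\ge0$ and $\Theta_i$ such that
\[
\dot f=1-f+\sum_ic_i(f\circ\Theta_i-f)
\]
is orthogonal to $\mathfrak k$. It is also orthogonal to constants, so we can solve $-f\,\Box_Jv=\dot f$. By \eqref{lin},
\[
\fm(J_{tv})=\Big(1-t-t\sum_ic_i\Big)f+t\sum_ic_i\,f\circ\Theta_i+t(1+tr_t),
\]
where $r_t$ is uniformly bounded and has mean zero. For small $t>0$, Lemma \ref{robust} gives $1+tr_t\prec f_{1/2}$. Since $G_u$ is concave in $u$, it follows that $\fm(J_{tv})\prec f_{t/2}$. By \eqref{nec} we get $\delta_{f_{t/2}}\ge1$, and Lemma \ref{strict} gives $\delta_f>1$.

Otherwise the projection lies in a half-space. So there is $0\ne h\in\mathfrak k$ with $\int h\,(f\circ\Theta)\,d\nu\le\int hf\,d\nu$ for all $\Theta$. By Theorem \ref{Katok}, $f$ maximizes this integral among all functions with its distribution. Hence $h(x)<h(y)$ implies $f(x)\le f(y)$, since otherwise we could increase the integral by exchanging values of $f$ near $x$ and $y$. Suppose $h(x)=h(y)$ and $f(x)<f(y)$. Then $h$ is constant on the non-empty open set $\{f(x)<f<f(y)\}$. This is impossible, since a non-zero Killing field cannot vanish on an open set. So $f$ is a non-decreasing function of $h$.
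\end{proof}

\begin{proof}[Proof of Theorem A]
It is known that $\delta(X)>1$ iff $X$ is K\"ahler--Einstein with discrete automorphism group \cite{BBJ21,BlJ20}. Together with Matsushima's theorem and \eqref{nec}, this gives (1) and (3) for $f=1$. In these two parts we now assume that $f$ is non-constant.

(1) If $\delta_f>1$, then $f\in\cR$ by Propositions \ref{major} and \ref{flex}. The converse follows from Lemma \ref{inward}.

(2) By \eqref{nec} and \eqref{Lip}, $\delta_f\ge1$ on the $L^1$-closure. Conversely, let $\delta_f\ge1$. If $f$ is non-constant, put $g=(f-\e)/(1-\e)\in\cP$ for small $\e>0$. Then $g_\e=f$, so $g\in\cR$ by Lemma \ref{strict} and (1). Also $g\to f$ in $C^\infty$ as $\e\to0$. If $f=1$, the same lemma with $\e=1$ shows that every non-constant element of $\cP$ lies in $\cR$.

(3) One direction is Lemma \ref{inward}. For the other, let $f$ be a non-decreasing function of a Killing potential $h$, and suppose $\delta_f>1$. By \eqref{Lip} and (1), $f_\e\in\cR$ for small $\e>0$.

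Let $h'$ be a Killing potential generating a circle action. Up to a constant shift, it defines a product test configuration whose geodesic ray has initial velocity $-h'$. Along this ray $L$ is affine, so $L^\NA=-\int h'f\,d\nu$ and $\lambda_\cX=(-h')^*$. The function $h$ is a limit of such $h'$. Applying \eqref{easy} to a metric realizing $f_\e$, and passing to the limit, we get
\[
-\int hf\,d\nu\ge\int_0^1(-h)^*(f_\e)_*=-\int hf_\e\,d\nu .
\]
So $\int h(f-1)d\nu\le0$. But this integral equals $\frac12\iint(h(x)-h(y))(f(x)-f(y))\,d\nu\,d\nu$, which is positive. Hence $\delta_f=1$, by \eqref{nec}.
\end{proof}

\subsection{Moment-weight equalities}

\begin{proof}[Proof of Corollary \ref{cor:MW}]
The inequalities $\ge$ follow from \eqref{easy}, by H\"older's and Jensen's inequalities. We prove the converse.

Let $\mathcal K$ be the closed convex hull in $C^0[0,1]$ of the functions $\min(\lambda_F,\tau)/A(F)$ with $\tau>0$. It is compact by \eqref{slab} and $T(F)\le A(F)/\alpha$. For bounded non-decreasing $g$ of mean $1$, put $\Gamma(g)=\max_{\kappa\in\mathcal K}\int\kappa g$. We have
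\[
\int_0^1\min(\lambda_F,\tau)\,g=\int_0^\tau G_g(v_F(t))\,dt ,
\]
and the integrand on the right is first positive and then non-positive. So $\Gamma(g)=1/\delta_{\tilde g}$, where $\tilde g\prec g$ is the density with $G_{\tilde g}=\max(G_g,0)$. If $\Gamma(g)<1$, there is therefore a metric with $e^\rho\prec g$. This is Proposition \ref{major}, or Theorem A(1) when $\tilde g=1$.

Let $Q(g)$ be either $\norm{g-1}_{L^p}$ or $\int g\log g$, the latter being $+\infty$ unless $g\ge0$. Put $Q_0=\inf_\omega Q(e^\rho)$. We have shown that $Q\ge Q_0$ on $\{\Gamma<1\}$. By \eqref{slab}, this set contains the density $\eta^{-1}1_{(1-\eta,1)}$ for small $\eta$. The Lagrange multiplier theorem for convex functions gives $c\ge0$ with
\begin{equation}\label{Lagr}
Q+c(\Gamma-1)\ge Q_0 .
\end{equation}
By the minimax theorem there is a single $\kappa\in\mathcal K$ with $Q(g)+c(\int\kappa g-1)\ge Q_0$ for all $g$ as above. Since $\kappa$ is non-increasing, this holds for every bounded $g$ of mean $1$.

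For the norm, take $g=1$, and then $g=1+tu$ with $\int u=0$ and $t\to\infty$. This gives
\[
\int c\kappa-c\ge Q_0,\qquad\min_b\norm{c\kappa-b}_{L^q}\le1 .
\]
For the entropy, take $g$ proportional to $e^{-c\kappa}$. This gives $-c-\log\int e^{-c\kappa}\ge Q_0$.

Now $c\kappa$ is a uniform limit of sums as in Lemma \ref{approx}, with $\sum_jc_jA(F_j)\to c$. The lemma yields test configurations with $L^\NA\le c+o(1)$ and $\int\lambda_\cX\to\int c\kappa$. In the first case they satisfy $\min_b\norm{\lambda_\cX-b}_{L^q}\le1+o(1)$; for $q=\infty$ this uses $\kappa(1)=0$. In the second case they satisfy $\int e^{-\lambda_\cX}\le\int e^{-c\kappa}+o(1)$. Both formulas follow.
\end{proof}

\subsection{Further consequences}

Recall that $X$ is K-semistable iff $\delta(X)\ge1$ \cite{BlJ20}, and K-polystable iff it is K\"ahler--Einstein \cite{CDS15,Berm16}. So Theorem A and Lemma \ref{strict} give:

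\begin{cor}
The manifold $X$ is K-semistable iff $\fm(\cO)$ contains every non-constant element of $\cP$. It is K-polystable iff $\fm$ is surjective.
\end{cor}

If we allow all diffeomorphisms, as in \cite{KW75}, only the extreme values of the function matter.

\begin{cor}
Let $u\in C^\infty(X)$ with $a=\min e^u<1<b=\max e^u$. Let $g$ be the non-decreasing density on $(0,1)$ that takes only the values $a$ and $b$. Then $u$ is, up to a diffeomorphism, the Ricci potential of a K\"ahler metric in $c_1(X)$ without Killing fields iff $\delta_g>1$.
\end{cor}

\begin{proof}
Every density with values in $[a,b]$ is majorized by $g$, which gives necessity. Conversely, choose a smooth probability volume form that is concentrated near a minimum point and a maximum point of $u$, and for which $e^u$ has mean $1$. By Moser's theorem, a diffeomorphism $\Psi$ pulls it back to $\nu$. Then $f=e^u\circ\Psi$ lies in $\cP$, and $G_f$ is as close to $G_g$ as we wish. Apply \eqref{Lip} and Theorem A.
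\end{proof}

\begin{exa}
Let $X$ be the blow-up of $\mathbb P^2$ at a point, with exceptional curve $F$. Then $f\in\cP$ lies in the closure of $\fm(\cO)$ iff
\[
S_f(F)=\int_0^2G_f\Big(\frac{9-(1+t)^2}{8}\Big)dt\le1,
\]
and $f\in\cR$ iff the inequality is strict.

Necessity follows from Theorem A. Conversely, since $S_1(F)=7/6$, some $g=f_\e$ with $0\le\e<1$ has $S_g(F)=1$. On the moment polygon, let $t$ be the lattice distance from the edge of $F$. By $S_g(F)=1$ and symmetry, the weight $g_*(v_F(t))$ has barycenter $0$. It is a limit of smooth positive weights with mean $1$ and barycenter $0$, and these are realized by toric solitons \cite{BB13,HL23}. So $\delta_f\ge\delta_g\ge1$ by \eqref{nec} and \eqref{Lip}. If the inequality is strict, then $\e>0$ and Lemma \ref{strict} applies.
\end{exa}

\section{Finiteness of the moment bodies}

\begin{proof}[Proof of Theorem B]
Let $g$ be a non-decreasing density with $\delta_g<1$. By Lemma \ref{approx} there is a weighted basis $(s_i,\lambda_i)$ of some $R_m$ whose test configuration satisfies $\ell:=L^\NA<\int\lambda_\cX g$. Let $v=c\ord_F$ attain the minimum in \eqref{LNA}. Then $\lambda_i\le v(s_i)/m+\ell-A(v)$ for all $i$. Passing to monomials gives $\lambda_\cX\le c\lambda_F+\ell-A(v)$. Integrating against $g$, we find $c>0$ and $S_g(F)>A(F)$.

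We show that $F$ is an lc place of a complement. Let $\Omega$ be the rational polytope of probability vectors $(p_i)$ with $\sum p_i\lambda_i\ge\ell$. It is non-empty, as the trivial valuation gives $\ell\le\max\lambda_i$. For a divisorial valuation $w$, linear programming duality gives
\[
\min_{p\in\Omega}\sum_ip_i\frac{w(s_i)}m=\max_{t\ge0}\Big[t\ell-\max_i\Big(t\lambda_i-\frac{w(s_i)}m\Big)\Big].
\]
By \eqref{LNA} applied to $w/t$, the right side is at most $A(w)$. For $w=v$ equality holds, by taking $t=1$.

Choose $k$ such that $k\Omega$ has integral vertices. The monomials $\prod_is_i^{kp_i}$, for the vertices $p$ of $\Omega$, span a linear system in $|-kmK_X|$. Its order along $w$ is at most $kmA(w)$, with equality for $v$. Let $D$ be a general member. By Bertini's theorem on a log resolution, $(X,D/km)$ is log canonical, and $F$ is an lc place of it. By \cite[Theorem 3.5]{BLX22}, an lc place of any such complement is an lc place of an $N$-complement, where $N$ depends only on $n$. This proves the first assertion.

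Fano manifolds of dimension $n$ form a bounded family \cite{KMM92}. So do the pairs $(X,\Gamma)$ with $\Gamma$ an $N$-complement. After stratification and \'etale base change, these pairs are the fibers of finitely many families over smooth connected bases, each with a fiberwise log resolution whose strata have irreducible fibers. Every lc place on a fiber is toroidal, so it extends over the whole family. Its log discrepancy is constant in the family. So is the function $v_F$, by invariance of log plurigenera; see \cite[proof of Proposition 4.1]{BLX22}.

Each of the finitely many families therefore determines one fixed system of inequalities $S_g(F)\le A(F)$. The set $\Pi(X)$ is cut out by the systems of those families in which $X$ occurs. There are only finitely many possibilities.
\end{proof}

By \eqref{Lip} and Lemma \ref{strict}, a non-constant $f\in\cP$ lies in $\cR$ iff $(f_\e)_*\in\Pi(X)$ for some $\e\in(0,1]$. So in each dimension only finitely many solvability criteria occur for non-constant $f$ in Theorem A(1). By \eqref{nec} and \eqref{Lagr}, each infimum in Corollary \ref{cor:MW} equals $\inf_{\Pi(X)}Q$. It therefore takes finitely many values in each dimension.

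\end{document}
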